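\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{opone}{Open Problem 1}
\newtheorem*{optwo}{Open Problem 2}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\bfu{\mathbf{u}}
\def\bfw{\mathbf{w}}
\def\eps{\varepsilon}
\def\Pp{\mathbb{P}}
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\SSS{\mathcal{S}}
\def\TTT{\mathcal{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Ergodicity of random wind-tree billiards]
{Ergodicity of the random Ehrenfest\\ wind-tree model on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{billiards, wind-tree model, ergodicity, time-quantitative density}
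\subjclass[2010]{37E35, 37A40, 60K37, 11K38}

\begin{document}

\begin{abstract}
Square trees are planted independently, with probability $p$, at the points of a diagonal lattice, and are allowed to overlap.
We prove that for every $0<p<1$ and almost every configuration, the billiard is ergodic on every component of the table for a dense $G_\delta$ set of directions.
This set has Hausdorff dimension at least $1/2$ in every arc.

A dense set of these directions is given explicitly, and does not depend on the configuration.
In the explicit directions every orbit that starts from a vertex of a tree is uniformly distributed, and for a dense subset of them it also becomes dense in polynomial time.
We obtain explicit ergodic directions for several random models with disjoint trees as well.

The usual renormalization by affine automorphisms is not available for a random table.
We replace it by a multi-scale percolation argument, which shows that the renormalized surfaces, although all different, converge.
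\end{abstract}

\maketitle

\section{Wind-tree billiards with random trees}

\subsection{From periodic to random configurations}\label{sec1}

The purpose of this paper is to prove ergodicity for a wind-tree billiard whose trees are random, at a fixed positive density.

The model is due to P. and T. Ehrenfest~\cite{EE}.
A point particle travels in the plane and is reflected by congruent square obstacles, the \textit{trees}, which have parallel sides and random positions.
Its velocity takes only four values.
The basic question is whether a single orbit, in a single configuration, explores evenly all the space available to it.

Most of what we know concerns the \textit{periodic} version of Hardy and Weber~\cite{HW}.
There almost every direction is recurrent, by Avila and Hubert~\cite{AH}.
However, Fr\k{a}czek and Ulcigrai~\cite{FU} showed, for rational and for typical side lengths, that almost no direction is ergodic.
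Hooper~\cite{Ho} found uncountably many ergodic directions for certain side lengths, by a method that applies to surfaces with affine multi-twists in two directions.
For other periodic surfaces, see the book~\cite{DHV} and the recent work of Berk and Lanneau~\cite{BL}.

Beyond the periodic case, there are three kinds of results.
Gallavotti~\cite{Ga} and Lutsko and T\'oth~\cite{LT} treat random trees in a limit where the density tends to zero.
Troubetzkoy~\cite{T} proves recurrence, and M\'alaga Sabogal and Troubetzkoy~\cite{MT1,MT2} prove ergodicity in almost every direction, for configurations that are generic in the sense of Baire.
Their configurations contain infinitely many almost closed rings of trees around the origin, and the results give no information on an unbounded component of a random table.
Finally, Beck, Chen and Yang~\cite{BCY} construct explicit orbits with time-quantitative density in their \textit{$f$-configurations}, where well separated trees are deleted from a periodic table.
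Their shortline method needs a common bound for the lengths of all streets, and a random table has no such bound.
They leave ergodicity open, and point to the lack of explicit ergodic directions in aperiodic models.
To our knowledge, not even one dense orbit has been found in an unbounded component of a table with independent random trees.

Here is our main model.
Let
\begin{displaymath}
\Lambda=\{(i,j)\in\Zz^2:i+j\mbox{ is even}\},
\end{displaymath}
and call the points of $\Zz^2\setminus\Lambda$ \textit{odd}.
Fix an even integer $s\ge2$ and a real number $0<p<1$.
For every $\lambda\in\Lambda$, independently and with probability~$p$, we plant the tree $\lambda+[0,s]^2$.
Trees may overlap.
After a rotation by $45$ degrees and a change of scale, these are the diamonds $\vert\xi\vert+\vert\eta\vert\le s/2$ centered at the open sites of Bernoulli percolation on~$\Zz^2$.
For large $s$ this is a fine discretization of the model with Poisson distributed trees.

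The \textit{table} is the complement of the union of the trees.
It has an unbounded component when $p$ is small.
We call the direction of a vector $(w_1,w_2)$ with $w_1w_2\ne0$ \textit{ergodic} if, for every component $\Omega$ of the table, the billiard flow on $\Omega\times\{(\pm w_1,\pm w_2)\}$ is ergodic with respect to Lebesgue measure.
In that case almost every orbit is dense, and is uniformly distributed in the sense of Hopf's ratio ergodic theorem.

\begin{thm}\label{thm-main}
Let $s\ge2$ be even and let $0<p<1$.
Then almost every configuration has the following properties.

\emph{(i)} If $k$ and $l$ are odd integers, then every orbit with initial slope $l/k$ that does not hit a vertex of a tree is periodic.

\emph{(ii)} The ergodic directions form a dense $G_\delta$ subset of the circle, and this set has Hausdorff dimension at least $1/2$ in every arc.
\end{thm}

We can name ergodic directions in advance.
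For a positive integer~$N$, call
\begin{displaymath}
\alpha=[a_0;a_1,a_2,\ldots]=a_0+\frac{1}{a_1+\frac{1}{a_2+\cdots}}
\end{displaymath}
\textit{$N$-admissible} if $a_n$ is a positive multiple of $((n+N)^9)!$ for every $n\ge0$.
Call a basis $\bfu,\bfw$ of $\Lambda$ an \textit{odd basis} if all four coordinates are odd.
The simplest example is $(1,1),(-1,1)$.

\begin{thm}\label{thm-explicit}
Let $\bfu,\bfw$ be an odd basis, and let $L\ge s+1$ be an integer that bounds the absolute values of their coordinates.
Let $N$ be an integer with
\begin{equation}\label{eq-N}
N\ge\max\{16L^2,\,p^{-2}(1-p)^{-10L^3}\}.
\end{equation}
Then for almost every configuration the following hold in the direction $\bfu+\alpha\bfw$, simultaneously for all $N$-admissible $\alpha$ and all components $\Omega$ of the table.

\emph{(i)} The direction is ergodic.

\emph{(ii)} Every orbit in $\Omega$ that starts from a vertex of a tree is uniformly distributed: for any two bounded polygons in~$\Omega$, the ratio of the times spent in them up to time $T$ tends to the ratio of their areas as $T\to\infty$.

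\emph{(iii)} Every half-infinite orbit is at distance $O((\log T)^{1/5})$ from its starting point at time~$T$.

\emph{(iv)} Suppose that $a_n=((n+N)^9)!$ for every~$n$.
Fix an orbit as in \emph{(ii)}, a bounded set $F\subset\Omega$ and $\eps>0$.
Then for all large~$r$, the initial segment of length $r^{1024+\eps}$ passes within $1/r$ of every point of~$F$.
\end{thm}

\begin{remark}
One direction can serve for all $s$ and~$p$.
Let $a_0=2$ and $a_{n+1}=(2^{a_n^4})!$.
Put $\bfu_{-1}=(1,1)$, $\bfu_0=(-1,1)$ and $\bfu_{n+1}=a_n\bfu_n+\bfu_{n-1}$.
Each pair $\bfu_{n-1},\bfu_n$ is an odd basis, and $\bfu_{-1}+\alpha\bfu_0$ is parallel to $\bfu_{n-1}+[a_n;a_{n+1},\ldots]\bfu_n$.
For this basis we can take $L=a_{n-1}^{1+o(1)}$ and $\log N=O(L^3)$, so $[a_n;a_{n+1},\ldots]$ is $N$-admissible when $n$ is large.
Thus for each $s$ and $p$ the direction $\bfu_{-1}+\alpha\bfu_0$ is almost surely ergodic.
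\end{remark}

We stress two limitations.
The lattice is essential to our proof.
Also, the directions that we construct have Lebesgue measure zero, and we do not decide what happens in almost every direction.

In Section~\ref{sec2} we show that in a dense set of rational directions all streets are finite, and long streets are rare.
Section~\ref{sec3} contains the main step: the damage that long streets do to the shortline process stays local forever.
This produces a limit surface, which we study in Section~\ref{sec4}.
We deduce ergodicity in Section~\ref{sec5}, and treat explicit orbits in Section~\ref{sec6}.
In Section~\ref{sec7} we complete the proof of Theorem~\ref{thm-main} and turn to models with disjoint trees.

\subsection{Closing the streets}\label{sec2}

Throughout, $\vert\cdot\vert$ is the maximum norm, and distances and diameters refer to it.
Let $Q(z,R)=\{z'\in\Zz^2:\vert z'-z\vert\le R\}$.

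A \textit{polysquare translation surface} consists of a countable set $X$ of unit squares and two permutations $h,v$ of~$X$.
The right edge of $x$ is glued to the left edge of~$xh$, and the top edge of $x$ to the bottom edge of~$xv$.
Permutations act on the right.
The \textit{streets} are the cycles, finite or infinite, of $h$ and of~$v$.
The \textit{components} are the orbits of the group generated by $h$ and~$v$.

We call the surface \textit{$K$-planar} if every square $x$ is assigned a \textit{site} $\pi(x)\in\Zz^2$, in such a way that no site carries more than $K$ squares, and
\begin{displaymath}
\vert\pi(xh)-\pi(x)\vert\le1,
\quad
\vert\pi(xv)-\pi(x)\vert\le1.
\end{displaymath}
A set of squares $\Gamma$ \textit{lies over} $Y$ if $\pi(\Gamma)\subset Y$, and \textit{passes through} $z$ if $z\in\pi(\Gamma)$.
Its diameter is that of~$\pi(\Gamma)$.

A random $K$-planar surface is \textit{$N$-tame} if $N\ge\max\{25,2K\}$ and there are independent random variables $\omega_z$, $z\in\Zz^2$, with the following property.
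Put $D=N^4$, and let $E_z$ be the event that some street through $z$ has diameter greater than~$D$.
Then for every~$z$,
\begin{equation}\label{eq-tame}
E_z\mbox{ is determined by }(\omega_{z'})_{z'\in Q(z,2D)},
\quad\mbox{and}\quad
\Pp(E_z)\le D^{-14}.
\end{equation}

We now put the model of Section~\ref{sec1} into this form.
Its table is made up of unit cells of the grid~$\Zz^2$, and its walls lie on integer lines.
Take four copies of the table, labelled by signs $(\epsilon_1,\epsilon_2)$.
Glue copies that differ only in $\epsilon_1$ along the vertical walls, and copies that differ only in $\epsilon_2$ along the horizontal walls.
This is the usual unfolded surface~$\SSS$, on which the billiard becomes a $1$-direction geodesic flow.
Since $2\Zz^2\subset\Lambda$, the map
\begin{displaymath}
(\xi,\eta;\epsilon_1,\epsilon_2)\mapsto(\epsilon_1\xi,\epsilon_2\eta)\bmod\Lambda
\end{displaymath}
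is a covering $\SSS\to\Rr^2/\Lambda$, branched at most over the two points of $\Zz^2/\Lambda$.

Observe that \textit{there is no branching over the odd point}.
Indeed, all vertices of trees belong to~$\Lambda$, so a tree that contains an odd point covers two adjacent cells, or all four cells, around it.
Hence an odd point in the closure of the table is an interior point, a point of a straight wall, or a \textit{concave corner}, where the walls of two trees cross and leave one free cell.
In each case it unfolds to points of total angle~$2\pi$.
An orbit that hits a concave corner therefore has a natural continuation: it turns back and retraces its own path.

Let $\bfu,\bfw$ be an odd basis.
By the observation, the lifts of the parallelogram spanned by $\bfu,\bfw$ tile~$\SSS$.
The linear map that takes $\bfu,\bfw$ to $(1,0),(0,1)$ turns $\SSS$ into a polysquare translation surface $\SSS(\bfu,\bfw)$, and turns the direction $\bfu+\alpha\bfw$ into the slope~$\alpha$.
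The center $(\bfu+\bfw)/2$ of the parallelogram is an odd point.
So the center line of any street projects to a billiard orbit through an odd point, with a slope $\pm l/k$ where $k,l\le L$ are positive odd integers.
Such an orbit never meets~$\Lambda$, and it meets an odd point whenever it has travelled a further horizontal distance~$k$.
It has therefore many chances to hit a concave corner exactly.

That concave corners cause retracing is an observation of Hauge and Cohen~\cite{HC}.
The use of half-lattice points to close streets is inspired by the role of Weierstrass points in the work of Hubert, Leli\`evre and Troubetzkoy~\cite{HLT} on periodic tables.

\begin{lem}\label{lem-trap}
Let $k,l\le L$ be positive odd integers, where $L\ge s+1$, and put $\kappa=p^2(1-p)^{10L^3}$.
Fix an odd point and an integer $j\ge1$.
The probability that some orbit of slope $\pm l/k$ through this point reaches distance $2Lj+1$ from it is at most $16(1-\kappa)^j$.
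\end{lem}

\begin{proof}
Let the point be $(\xi_0,\eta_0)$, and fix one of the four initial velocities.
For an integer $R\ge\xi_0$, let $G_R$ be the event that the orbit exists and reaches the line $\xi=R+1/2$ before it hits a concave corner.
Call the tree at $\lambda=(\lambda_1,\lambda_2)$ \textit{old} if $\lambda_1\le R$, and \textit{new} otherwise.
New trees lie in $\xi\ge R+1$.
So the old trees determine~$G_R$, and also the point $(R+1/2,\eta_1)$ and the velocity with which the line is first reached.

Condition on the old trees, and suppose that $G_R$ holds.
Continue the orbit as if there were no new trees.
No old tree has its left side in $\xi>R$, so this continuation always moves to the right, and it is straight in $\xi>R+s$.
It passes through an odd point $c=(c_1,c_2)$ with
\begin{displaymath}
R+s+2\le c_1\le R+s+1+k\le R+2L,
\end{displaymath}
and until then it stays in the rectangle $[R,R+2L]\times[\eta_1-2L^2,\eta_1+2L^2]$.
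At most $10L^3$ possible new trees meet this rectangle.
Among them, consider the tree at $(c_1,c_2-1)$, together with the tree at $(c_1-1,c_2)$ if the continuation moves upwards at~$c$, or the tree at $(c_1-1,c_2-s)$ if it moves downwards.
These two trees form a concave corner at~$c$, and they do not meet the continuation before~$c$.
With conditional probability at least~$\kappa$, they are present and no other new tree meets the rectangle.
The true orbit then hits this corner, and $G_{R+2L}$ fails.

Hence $\Pp(G_{\xi_0+2Lj})\le(1-\kappa)^j$.
By symmetry the same bound holds for the other three coordinate half-planes.
After a concave corner an orbit retraces itself, so a complete orbit through our point consists, as a set, of its two halves up to their first concave corners.
It remains to sum over four velocities and four half-planes.
\end{proof}

\begin{lem}\label{lem-tame}
Under the hypotheses of Theorem~\ref{thm-explicit}, the surface $\SSS(\bfu,\bfw)$ is $N$-tame, and almost surely all its streets are finite.
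\end{lem}

\begin{proof}
Divide the plane into the blocks $2Lz+[0,2L)^2$, $z\in\Zz^2$.
Let $\omega_z$ record the trees planted at the points of $\Lambda$ in block~$z$.
Let $\pi(x)$ be the block that contains the odd point under the center of~$x$.
A block contains $2L^2$ odd points, and each lies under at most four centers.
The centers of neighboring squares are at distance at most $L$ in the table.
So the surface is $8L^2$-planar.

The event $E_z$ depends only on the blocks in $Q(z,D+2)$.
If it occurs, then an orbit through one of the odd points of block~$z$, in one of the two street directions, reaches distance $2L(D/2-1)$.
By Lemma~\ref{lem-trap} with $j=\lceil D/4\rceil$, and by \eqref{eq-N},
\begin{displaymath}
\Pp(E_z)\le64L^2e^{-\kappa D/4}\le4Ne^{-N^3/4}\le N^{-56}=D^{-14}.
\end{displaymath}
Letting $j\to\infty$ in Lemma~\ref{lem-trap} shows that almost surely every street is bounded, and so finite.
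\end{proof}

\subsection{Iterating the shortline process without symmetry}\label{sec3}

In view of Lemma~\ref{lem-tame}, Theorem~\ref{thm-explicit} is a special case of the following result.
A \textit{corner geodesic} is one that starts from the bottom left vertex of a square.

\begin{thm}\label{thm-general}
For an $N$-tame random surface, the following hold almost surely, simultaneously for all components and all $N$-admissible slopes~$\alpha$.

\emph{(i)} The geodesic flow of slope $\alpha$ on the component is ergodic.

\emph{(ii)} For every corner geodesic and any two polygons, each contained in a square of the component, the ratio of the times spent in them tends to the ratio of their areas.

\emph{(iii)} At time~$T$, any half-infinite geodesic is in a square $x$ with $\vert\pi(x)\vert=O((\log T)^{1/5})$.

\emph{(iv)} Suppose that $a_n=((n+N)^9)!$ for every~$n$.
Fix a corner geodesic, a square of its component and $\eps>0$.
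Then for all large~$r$, the initial segment of length $r^{1024+\eps}$ passes within $1/r$ of every point of this square.
\end{thm}

The proof occupies Sections \ref{sec3}--\ref{sec6}.
Define permutations of $X$ by
\begin{equation}\label{eq-sigma}
\sigma_{-1}=h,
\quad
\sigma_0=v,
\quad
\sigma_{n+1}=\sigma_n^{a_n}\sigma_{n-1},
\quad
n\ge0.
\end{equation}
This is an algebraic form of the shortline process of~\cite{BCY}: the pair $\sigma_{n-1},\sigma_n$ describes the surface after $n$ continued fraction steps.
We call the cycles of these two permutations the \textit{streets of stage~$n$}.

If all street lengths divide all digits, as in~\cite{BCY}, then $\sigma_{n+1}=\sigma_{n-1}$ and the surface never changes.
In our case some street lengths do not divide~$a_n$.
Such a street reconnects all the streets that cross it, and this can create longer streets at the next stage.
The following lemma says that the process nevertheless stops locally.

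\begin{lem}\label{lem-uniform}
For an $N$-tame random surface, there are random variables $\rho(z)\ge1$, $z\in\Zz^2$, with
\begin{equation}\label{eq-tail}
\Pp(\rho(z)>t)\le10t^{-7},
\quad
t\ge N^4,
\end{equation}
such that for every $N$-admissible~$\alpha$, every street of every stage through $z$ has diameter at most~$\rho(z)$.
\end{lem}

We first bound the speed at which the damage spreads.
Connectivity in $\Zz^2$ refers to steps of maximum norm~$1$.
For $Y\subset\Zz^2$, let $Y[R]$ be the union of the boxes $Q(y,R)$, $y\in Y$.
We say that $Y$ \textit{confines stage $n$ at scale~$D$} if every street of stage $n$ with diameter greater than $D$ lies over a single connected component of~$Y$.
Any superset of $Y$ then has the same property.

\begin{lem}\label{lem-spread}
Suppose that $Y$ confines stage $n$ at scale~$D$, and that $a_n$ is divisible by every positive integer up to $K(D+1)^2$.
Then $Y[D]$ confines stage $n+1$ at scale~$D$.
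\end{lem}

\begin{proof}
Call a cycle \textit{long} if its diameter exceeds~$D$, and \textit{short} otherwise.
A short cycle has at most $K(D+1)^2$ squares, so $\tau=\sigma_n^{a_n}$ moves only squares on long cycles of~$\sigma_n$.

For a component $C$ of~$Y[D]$, let $Z_C$ be the union of the cycles of $\sigma_{n-1}$ that pass through a site of $Y\cap C$.
Note that $Y\cap C$ is a union of components of~$Y$.
So each of these cycles is short or lies over $Y\cap C$, and therefore $Z_C$ lies over~$C$.
If $\tau$ moves a square of~$Z_C$, then the $\sigma_n$-cycle of this square is long and passes through~$C$.
It then lies over $Y\cap C$, and is contained in~$Z_C$.
Thus $Z_C$ is a union of cycles of $\tau$ and a union of cycles of~$\sigma_{n-1}$.
Hence it is a union of cycles of $\sigma_{n+1}=\tau\sigma_{n-1}$.

No square outside all the sets $Z_C$ lies over~$Y$.
On these squares $\sigma_{n+1}=\sigma_{n-1}$, and the cycles are short.
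So every long cycle of $\sigma_{n+1}$ lies over one component~$C$.
For $\sigma_n$ this holds by hypothesis.
\end{proof}

We combine this with a hierarchy of sparse bad sites, a device that we borrow from the theory of fault-tolerant cellular automata and tilings; see G\'acs~\cite{G} and Durand, Romashchenko and Shen~\cite{DRS}.

\begin{proof}[Proof of Lemma~\ref{lem-uniform}]
For $j\ge0$, put
\begin{displaymath}
N_j=N^{(3/2)^j},
\quad
D_j=N_j^4,
\quad
R_j=N_{j+1}D_j,
\quad
n_j=\lceil N_j\rceil-N.
\end{displaymath}
Then $n_0=0$ and $D_{j+1}=D_j^{3/2}$.
Since $N\ge25$, we have
\begin{equation}\label{eq-scales}
R_j\le D_{j+1}/5
\quad\mbox{and}\quad
D_j\le D_{j+1}/625.
\end{equation}
Since $N\ge2K$, we have $K(D_j+1)^2\le N_j^9$, and so
\begin{equation}\label{eq-divide}
a_n\mbox{ is divisible by every positive integer up to }K(D_j+1)^2,
\quad
n\ge n_j.
\end{equation}

Call a site $z$ \textit{$0$-bad} if $E_z$ occurs.
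Call it \textit{$(j+1)$-bad} if $Q(z,D_{j+1})$ contains two $j$-bad sites at distance greater than $4D_j$ from each other.
Let $Y_j$ be the set of $j$-bad sites.
It does not depend on~$\alpha$.
By \eqref{eq-tame} and induction, the event $z\in Y_j$ is determined by the variables in $Q(z,2D_j)$.
Two such events at distance greater than $4D_j$ are therefore independent.
This gives by induction
\begin{equation}\label{eq-bad}
\Pp(z\in Y_j)\le D_j^{-14},
\end{equation}
because $(2D_{j+1}+1)^4D_j^{-28}\le81D_j^{-22}\le D_j^{-21}=D_{j+1}^{-14}$.

Next we make two deterministic observations.

(a) \textit{Every component of $Y_j[R_j]$ with diameter greater than $D_{j+1}$ is contained in~$Y_{j+1}$.}
Indeed, if $z$ lies in such a component, then so does some $z'$ with $\vert z'-z\vert=\lfloor D_{j+1}/2\rfloor$.
There are $j$-bad sites within $R_j$ of $z$ and of~$z'$.
By \eqref{eq-scales}, both lie in $Q(z,D_{j+1})$, and their distance is at least $D_{j+1}/10-1>4D_j$.

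(b) \textit{At scale~$D_j$, the set $Y_j$ confines stage~$n_j$, and $Y_j[R_j]$ confines every stage $n$ with $n_j\le n\le n_{j+1}$.}
For $j=0$ the first assertion is the definition of~$Y_0$, since an original street has a connected set of sites.
For any $j$ the second assertion follows from the first by Lemma~\ref{lem-spread} and \eqref{eq-divide}, as $n_{j+1}-n_j\le N_{j+1}$.
Together with~(a), it gives the first assertion for $j+1$.

Let $J=J(z)$ be the least integer $J\ge0$ such that $Q(z,D_{i+1})\cap Y_i=\emptyset$ for every $i\ge J$, and put $\rho(z)=D_J$.
If there is no such integer, put $J=\rho(z)=\infty$.
By \eqref{eq-bad},
\begin{displaymath}
\Pp(J>j)\le\sum_{i\ge j}9D_{i+1}^2D_i^{-14}\le10D_j^{-11}.
\end{displaymath}
For $D_j\le t<D_{j+1}$ the right hand side is at most $10t^{-22/3}$.
This proves \eqref{eq-tail}.

Suppose that $J$ is finite.
We show that every street through $z$ has diameter at most~$D_J$.
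Consider first a stage $n\le n_J$.
If $n=n_J$, the claim follows from (b), as $z\not\in Y_J$.
Otherwise $n_j\le n<n_{j+1}$ for some $j<J$.
By~(b), a street of diameter greater than $D_J$ lies over a component of $Y_j[R_j]$.
By repeated use of~(a), this component is contained in $Y_{j+1},\ldots,Y_J$, so it does not contain~$z$.

For later stages we use induction.
Let $n\ge n_J$, and choose $i\ge J$ with $n_i\le n<n_{i+1}$.
Let $x$ be a square at~$z$, and suppose that its $\sigma_{n-1}$-cycle $\Gamma$ has diameter at most~$D_J$.
Since $D_J+R_i\le D_{i+1}$, no site of $\Gamma$ belongs to $Y_i[R_i]$.
By~(b), every cycle of $\sigma_n$ that meets $\Gamma$ has diameter at most~$D_i$.
By \eqref{eq-divide}, $\sigma_n^{a_n}$ fixes every square of~$\Gamma$.
So $\Gamma$ is also the $\sigma_{n+1}$-cycle of~$x$.
\end{proof}

\subsection{The limit surface and its random walk}\label{sec4}

By \eqref{eq-tail} and the Borel--Cantelli lemma, almost surely there is a constant $C_0$ such that
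\begin{equation}\label{eq-growth}
\rho(z)\le C_0(1+\vert z\vert)^{1/2},
\quad
z\in\Zz^2.
\end{equation}
The second moments of the $\rho(z)$ are uniformly bounded.
So the sum below has expectation $O(\log R)$, and by Fatou's lemma, almost surely
\begin{equation}\label{eq-energy}
\liminf_{R\to\infty}\frac{1}{(\log R)^2}\sum_{\vert z\vert\le2R}\frac{\rho(z)^2}{(1+\vert z\vert)^2}=0.
\end{equation}
We fix a surface that satisfies \eqref{eq-growth} and \eqref{eq-energy}, and an $N$-admissible~$\alpha$.
The rest of the proof is deterministic.
From now on $X$ denotes one component, and $o$ denotes any fixed square of it.

A \textit{step} is a move from a square to a square on the same street of some stage.
We allow the two squares to be equal.
Write $\Vert x\Vert=(1+\vert\pi(x)\vert)^{1/2}$.
By \eqref{eq-growth},
\begin{equation}\label{eq-step}
\mbox{a step increases }\Vert x\Vert\mbox{ by at most }C_0.
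\end{equation}

A street through $x$ has at most $K(C_0\Vert x\Vert+1)^2$ squares.
If $n$ is large and $\Vert x\Vert\le n^3$, this is at most $(n+N)^9$, and so
\begin{equation}\label{eq-frozen}
x\sigma_m^{a_m}=x
\quad\mbox{and}\quad
x\sigma_{m+1}=x\sigma_{m-1},
\quad
m\ge n.
\end{equation}
Hence the pointwise limit $\sigma_n^*=\lim_{k\to\infty}\sigma_{n+2k}$ exists, and depends only on the parity of~$n$.
By Lemma~\ref{lem-uniform}, it is a permutation whose cycles through $z$ have diameter at most~$\rho(z)$.
The pair $\sigma_1^*,\sigma_0^*$ is the \textit{limit surface}.

Call a square $x$ \textit{$n$-near} if $\Vert x\Vert\le n^2$.
Fix $n_*$ so large that for every $n\ge n_*$ and every $n$-near square~$x$, every step from $x$ ends in an $(n+1)$-near square, and \eqref{eq-frozen} holds on all streets through~$x$.
In particular, the $\sigma_n$-cycle of $x$ is then its $\sigma_n^*$-cycle, and has length dividing~$a_n$.
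By \eqref{eq-step}, all squares within $n+1$ steps of a fixed square are $n$-near when $n$ is large.

\begin{lem}\label{lem-connected}
The limit surface is connected.
\end{lem}

\begin{proof}
Fix $x\in X$.
We claim that for every~$n$, the square $x$ is joined to $xh$ and to $xv$ by paths with edges of the forms $\{y,y\sigma_{n-1}\}$ and $\{y,y\sigma_n\}$, where $y$ is within $n$ steps of~$x$.
This is trivial for $n=0$.
To pass to $n+1$, replace an edge $\{y,y\sigma_{n-1}\}$ by a path along the $\sigma_n$-cycle from $y$ to $y'=y\sigma_n^{-a_n}$, followed by the edge from $y'$ to $y'\sigma_{n+1}=y\sigma_{n-1}$.
This proves the claim.
For large $n$ all the squares $y$ are $n$-near, so by \eqref{eq-frozen} all the edges belong to the limit surface.
\end{proof}

Let $P_n$ be the operator that averages a function on $X$ over each cycle of~$\sigma_n^*$.
It depends only on the parity of~$n$.
It is a symmetric stochastic matrix with finitely many nonzero entries in each row, and an orthogonal projection on~$\ell^2(X)$.
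Put
\begin{displaymath}
M=P_0P_1P_0.
\end{displaymath}
This matrix is stochastic, symmetric and positive semidefinite.
It has a positive diagonal, and it is irreducible by Lemma~\ref{lem-connected}.
We use two classical results on Markov chains.
The first is the Dirichlet criterion; see Woess~\cite[Theorem~2.12]{W}.
The second is due to Orey~\cite{O2}.

\begin{theorema}
An irreducible symmetric Markov chain $M$ is recurrent if there are finitely supported functions $g$ with $g(o)\to1$ and $\langle g,g-Mg\rangle\to0$.
\end{theorema}

\begin{theoremb}
For an irreducible, aperiodic and recurrent Markov chain $M$ on a countable set, $\sum_y\vert M^k(x,y)-M^k(x',y)\vert\to0$ as $k\to\infty$, for all $x,x'$.
\end{theoremb}

\begin{lem}\label{lem-walk}
The chain $M$ is recurrent.
Moreover, for all $x,y\in X$ and $j\ge0$,
\begin{equation}\label{eq-ratio}
\lim_{k\to\infty}\frac{M^{k-j}(x,y)}{M^k(o,o)}=1.
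\end{equation}
\end{lem}

\begin{proof}
Since $P_0$ and $P_1$ are orthogonal projections,
\begin{align*}
\langle g,g-Mg\rangle
&=\Vert g-P_0g\Vert_2^2+\Vert(1-P_1)P_0g\Vert_2^2\\
&\le3\Vert g-P_0g\Vert_2^2+2\Vert g-P_1g\Vert_2^2.
\end{align*}
Take $g(x)=\max\{0,1-\log(1+\vert\pi(x)\vert)/\log R\}$ with $R$ large.
By \eqref{eq-growth}, we have $\rho(z)\le\vert z\vert/2$ for all but finitely many~$z$.
So for a square $x$ at~$z$, and $i=0,1$,
\begin{displaymath}
\vert g(x)-P_ig(x)\vert=O\left(\frac{\rho(z)}{(1+\vert z\vert)\log R}\right),
\end{displaymath}
and the left hand side vanishes if $\vert z\vert>2R$.
Recurrence now follows from \eqref{eq-energy} and Theorem~A.

The limit \eqref{eq-ratio} is Orey's strong ratio limit property~\cite{O1}, and we recall its short proof in our case.
By the spectral theorem, $M^k(x,x)$ is the $k$-th moment of a measure on $[0,1]$.
So the ratios $M^{k+1}(x,x)/M^k(x,x)$ are nondecreasing and at most~$1$, and by recurrence they tend to~$1$.
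By irreducibility, $M^k(x,y)=O(M^k(o,o))$ for fixed $x,y$.
The Cauchy--Schwarz inequality for the positive semidefinite matrix $M^k-M^{k+1}$ then shows that $(M^k-M^{k+1})(x,y)/M^k(o,o)\to0$.
Therefore any pointwise limit point of $M^k(x,y)/M^k(o,o)$ is a nonnegative harmonic function of each variable.
By recurrence it is constant, and so equal to~$1$.
\end{proof}

\subsection{From the random walk to ergodicity}\label{sec5}

We now connect the permutations \eqref{eq-sigma} with geodesics.
For $x\in X$ and $t\in I_0=(-\alpha,1)$, let $(x,t)$ denote the chord $\eta=\alpha\xi+t$ of the square $x=[0,1]^2$.
A geodesic passes from this chord to the chord
\begin{displaymath}
\TTT(x,t)=\begin{cases}
(xv,t-1),&t>1-\alpha,\\
(xh,t+\alpha),&t<1-\alpha.
\end{cases}
\end{displaymath}
The map $\TTT$ preserves Lebesgue measure on $X\times I_0$, and the flow is ergodic if and only if $\TTT$ is.
The corner geodesic from $o$ is the orbit of $(o,0)$.

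Put $\ell_0=\alpha$, $\ell_1=1$ and $\ell_{n+2}=\ell_n-a_n\ell_{n+1}$, so that $\ell_n/\ell_{n+1}=[a_n;a_{n+1},\ldots]$.
Split the interval $I_n=(-1)^n(-\ell_n,\ell_{n+1})$ into
\begin{displaymath}
A_n=(-1)^n(\ell_{n+1}-\ell_n,\ell_{n+1})
\quad\mbox{and}\quad
B_n=(-1)^n(-\ell_n,\ell_{n+1}-\ell_n),
\end{displaymath}
of lengths $\ell_n$ and~$\ell_{n+1}$.
Note that $0\in A_n$.
Up to endpoints, we have
\begin{equation}\label{eq-pieces}
\begin{aligned}
A_n&=B_{n+1}\cup\bigcup_{i=0}^{a_n-1}(A_{n+1}-(-1)^ni\ell_{n+1}),\\
B_n&=A_{n+1}-(-1)^na_n\ell_{n+1},
\end{aligned}
\end{equation}
and the union is disjoint.
The first return map of $\TTT$ to $X\times I_n$ is
\begin{equation}\label{eq-return}
\TTT_n(x,t)=\begin{cases}
(x\sigma_n,t-(-1)^n\ell_{n+1}),&t\in A_n,\\
(x\sigma_{n-1},t+(-1)^n\ell_n),&t\in B_n.
\end{cases}
\end{equation}
This follows by induction from \eqref{eq-sigma} and \eqref{eq-pieces}.
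A point of $B_{n+1}$ returns to $I_{n+1}$ after one use of the first branch, and a point of $A_{n+1}$ returns after $a_n$ uses of the first branch and one use of the second.

The successive images of $\{y\}\times A_n$ under~$\TTT$, before the return to $X\times I_n$, are the \textit{floors} of the \textit{$A_n$-tower at~$y$}.
We define $B_n$-towers in the same way.
These are the \textit{towers of level~$n$}, and their floors partition $X\times I_0$.
Their heights are $H_n$ and $H_{n-1}$ respectively, where $H_{-1}=H_0=1$ and $H_{n+1}=a_nH_n+H_{n-1}$.

Since $(-1)^n\ell_{n+1}\equiv H_n$ modulo $1+\alpha$, all endpoints of floors are congruent to positive integers.
They belong to geodesics that later run into a vertex.
A geodesic of irrational slope meets a vertex at most once, so we may ignore these endpoints.

We record three consequences of \eqref{eq-pieces} and \eqref{eq-return}.

(1) An orbit that climbs the $A_{n+1}$-tower at $y$ climbs in turn the $A_n$-towers at $y\sigma_n^i$, $0\le i<a_n$, and the $B_n$-tower at $y\sigma_n^{a_n}$.
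An orbit that climbs the $B_{n+1}$-tower at $y$ climbs the $A_n$-tower at~$y$.
So if a tower of level $n$ at $y$ has a floor in the square~$x$, then there is a chain $x=x_0,x_1,\ldots,x_n=y$ in which $x_{i+1}$ lies on the $\sigma_i$-cycle of~$x_i$.
In particular, $y$ is within $n$ steps of~$x$.

(2) Each square contains $H_n$ floors of $A_n$-towers and $H_{n-1}$ floors of $B_n$-towers.
Since $H_{n-1}\ell_n\le H_n\ell_n/a_{n-1}\le(1+\alpha)/a_{n-1}$, there are $o(1/\ell_n)$ floors of the second kind.
So for a fixed interval $I\subset I_0$, the number of floors of $A_n$-towers contained in $\{x\}\times I$, and the number of those that meet it, are both $(\vert I\vert+o(1))/\ell_n$.

(3) Let $\mu$ be a locally finite measure on $X\times I_0$ such that, in each tower of level $n+1$, the map $\TTT$ carries $\mu$ on one floor to $\mu$ on the next.
Write $\mu(x,I)=\mu(\{x\}\times I)$.
Then
\begin{align*}
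\mu(x,A_n)&=\sum_{i=0}^{a_n-1}\mu(x\sigma_n^{-i},A_{n+1})+\mu(x,B_{n+1}),\\
\mu(x,B_n)&=\mu(x\sigma_n^{-a_n},A_{n+1}).
\end{align*}
If $n\ge n_*$ and $x$ is $n$-near, then the sum runs a whole number of times around a street of the limit surface, and we obtain
\begin{equation}\label{eq-recursion}
\begin{aligned}
\mu(x,A_n)&=a_n\sum_yP_n(x,y)\mu(y,A_{n+1})+\mu(x,B_{n+1}),\\
\mu(x,B_n)&=\mu(x,A_{n+1}).
\end{aligned}
\end{equation}
A link of this kind between invariant measures and a random walk is at the center of Hooper's work~\cite{Ho}.
There it comes from affine automorphisms, while here it holds only near the origin and at late stages.

\begin{proof}[Proof of Theorem~\ref{thm-general}(i)]
Let $\mu$ be the restriction of Lebesgue measure to a $\TTT$-invariant set, and put $f_n(x)=\mu(x,A_n)/\ell_n\in[0,1]$.
For $n\ge n_*$ and $n$-near~$x$, \eqref{eq-recursion} gives
\begin{displaymath}
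f_n(x)=\left(1-\frac{\ell_{n+2}}{\ell_n}\right)P_nf_{n+1}(x)+\frac{\ell_{n+2}}{\ell_n}f_{n+2}(x),
\end{displaymath}
so that $\vert f_n(x)-P_nf_{n+1}(x)\vert\le1/a_n$.
Only $(n+1)$-near squares occur in $P_nf_{n+1}(x)$, so we can iterate.
For even $n$ and every $k\ge1$, we get
\begin{displaymath}
\vert f_n(x)-M^kf_{n+2k+1}(x)\vert\le\eps_n,
\quad\mbox{where}\quad
\eps_n=\sum_{i\ge n}\frac{1}{a_i}.
\end{displaymath}
Let $k\to\infty$.
By Lemma~\ref{lem-walk} and Theorem~B, we have $\vert f_n(x)-f_n(x')\vert\le2\eps_n$ for all $n$-near $x,x'$.
Since $\eps_n\to0$, there are a constant $c$ and a sequence of even $n$ along which $f_n\to c$, uniformly on the $n$-near squares.

Fix a square $x$ and an interval $I\subset I_0$.
By~(1), for large $n$ in this sequence, every floor of an $A_n$-tower in $x$ has $\mu$-measure $(c+o(1))\ell_n$, uniformly.
By~(2), it follows that $\mu(x,I)=c\vert I\vert$.
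So the indicator function of the invariant set is almost everywhere equal to the constant~$c$.
\end{proof}

\subsection{Uniformity and time-quantitative density of explicit orbits}\label{sec6}

For $n\le m$, let $U_n^m(x,y)$ be the number of visits to $\{x\}\times A_n$ by an orbit that climbs the $A_m$-tower at~$y$.
Then $U_m^m$ is the identity matrix, and we put $U_{m+1}^m=0$.
We apply \eqref{eq-recursion} to the counting measure of this climb.
For $n_*\le n<m$, it shows that
\begin{equation}\label{eq-U}
U_n^m=a_nP_nU_{n+1}^m+U_{n+2}^m
\end{equation}
in every row that belongs to an $n$-near square.

\begin{lem}\label{lem-count}
Let $n\ge n_*$ be even, let $x$ and $o$ be $n$-near, and let $y\in X$.
Then $U_n^m(x,y)/U_n^m(o,o)\to1$ as $m\to\infty$ through odd values.
\end{lem}

\begin{proof}
Write $m-n=2k+1$, and iterate \eqref{eq-U}.
We get the sum of all the products that arise from $(a_nP_n)\cdots(a_{m-1}P_{m-1})$ by deleting disjoint pairs of adjacent factors.
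After $j$ pairs are deleted, the remaining projections still alternate, and their product is $M^{k-j}P_0$.
This equals $M^{k-j}$ if $j<k$.
Therefore
\begin{displaymath}
U_n^m(x,y)=a_n\cdots a_{m-1}\sum_{j=0}^kc_{j,m}(M^{k-j}P_0)(x,y),
\end{displaymath}
where the coefficients do not depend on $x,y$, and satisfy $c_{0,m}=1$ and
\begin{displaymath}
0\le c_{j,m}\le\frac{1}{j!}\left(\sum_i\frac{1}{a_ia_{i+1}}\right)^j\le\frac{1}{j!}.
\end{displaymath}
Moreover, $(M^{k-j}P_0)(x,y)\le M(x,x)^{-j}M^k(x,y)$ for $k\ge1$.
By \eqref{eq-ratio} and dominated convergence,
\begin{displaymath}
U_n^m(x,y)\sim a_n\cdots a_{m-1}M^k(o,o)\sum_{j=0}^kc_{j,m},
\end{displaymath}
and the right hand side does not depend on $x,y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}(ii)]
Let $V_q(x,I)$ be the number of the first $q$ chords of the corner geodesic from $o$ that belong to $\{x\}\times I$.
Fix a large even~$n$.
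Given a large~$q$, choose the odd $m$ with $H_{m+1}\le q<H_{m+3}$.

The first $q$ chords lie in the $A_{m+3}$-tower at~$o$.
By~(1), they split into climbs of towers of level $m$ at squares within three steps of~$o$.
These squares belong to a finite set that does not depend on~$q$.
There are $b\ge a_m$ complete climbs of $A_m$-towers.
Apart from these, there are at most $b/a_m$ complete climbs of $B_m$-towers, and at most one incomplete climb.
By (1) again, an orbit in the $B_m$-tower at $y$ visits $\{x\}\times A_n$ at most $U_n^m(x,y)$ times.
So Lemma~\ref{lem-count} gives $V_q(x,A_n)\sim bU_n^m(o,o)$ for every $n$-near~$x$.
Thus, as $q\to\infty$,
\begin{equation}\label{eq-equal}
V_q(x,A_n)\sim V_q(o,A_n)\to\infty
\quad\mbox{for every $n$-near }x.
\end{equation}

Now fix $x$ and~$I$, and let $n$ be large in terms of~$x$.
The numbers of visits to two floors of the same tower differ by at most~$1$.
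Also $V_q(y,B_n)\le V_q(y\sigma_n^{-1},A_n)$, since under $\TTT_n$ a visit to $B_n$ directly follows a visit to~$A_n$.
By (1), (2) and \eqref{eq-equal}, the upper and lower limits of
\begin{displaymath}
\frac{\ell_nV_q(x,I)}{V_q(o,A_n)}
\end{displaymath}
as $q\to\infty$ both tend to $\vert I\vert$ as $n\to\infty$.
Hence $V_q(x,I)/V_q(x',I')\to\vert I\vert/\vert I'\vert$ for all $x,x',I,I'$.
The length of the intersection of the chord $(x,t)$ with a polygon in $x$ is a Riemann integrable function of~$t$.
Its integral is a constant multiple of the area.
Approximating this function from above and below by step functions completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}(iii)]
Any $H_{n-1}$ consecutive chords lie in at most two consecutive towers of level~$n$.
By (1) and \eqref{eq-return}, their squares are within $2n+1$ steps of each other.
By \eqref{eq-step}, the first $H_{n-1}$ chords of a given geodesic thus lie in squares with $\vert\pi(x)\vert=O(n^2)$.
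Since $\log a_i\ge(i+N)^9$, we have $n=O((\log H_{n-2})^{1/10})$.
A geodesic of length $T$ has $O(T)$ chords, and we take the least $n$ for which $H_{n-1}$ exceeds their number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}(iv)]
Let the geodesic start from~$o$, and let $x$ be the given square.
Suppose that the $A_n$-tower at $y$ has a floor in~$x$, and consider the chain $x=x_0,\ldots,x_n=y$ in~(1).
There is an index~$i_0$, depending only on~$x$, such that $x_i$ is $i$-near for every $i\ge i_0$.
We may assume that $i_0\ge n_*$.
From this index on, the chain moves alternately along the two kinds of streets of the limit surface.
Moreover, $x_{i_0}$ lies in a fixed finite set.
By Lemma~\ref{lem-connected}, there is an integer $C=C(x,o)$ such that $y$ is joined to $o$ by $n+C$ such alternating moves, beginning with either kind.
With $m=2n+C$ and $n$ large, \eqref{eq-U} gives
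\begin{displaymath}
U_n^m(y,o)\ge(P_nP_{n+1}\cdots P_{m-1})(y,o)>0.
\end{displaymath}

So the first $H_m$ chords of the geodesic visit every floor of an $A_n$-tower in~$x$.
By \eqref{eq-pieces}, every floor of level $n-1$ contains such a floor.
Hence these chords pass within $\ell_{n-1}$ of every point of~$x$.
For our digits $\log a_i\sim9i^9\log i$, and therefore
\begin{displaymath}
\log H_n\sim\log\frac{1}{\ell_n}\sim\frac{9}{10}n^{10}\log n.
\end{displaymath}
Choose the least $n$ with $\ell_{n-1}\le1/r$.
Then $H_{2n+C}=r^{2^{10}+o(1)}$.
\end{proof}

This completes the proof of Theorem~\ref{thm-general}, and with it the proof of Theorem~\ref{thm-explicit}.

\subsection{Generic directions, and disjoint trees}\label{sec7}

For the dimension bound we use a standard estimate; see Falconer~\cite[Example~4.6]{F}.

\begin{theoremc}
Suppose that in the construction of a Cantor set, every interval of level $n-1$ contains at least $m_n\ge2$ intervals of level~$n$, separated by gaps of length at least~$\delta_n$, where $\delta_n$ is decreasing.
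Then its Hausdorff dimension is at least
\begin{displaymath}
\liminf_{n\to\infty}\frac{\log(m_1\cdots m_{n-1})}{-\log(m_n\delta_n)}.
\end{displaymath}
\end{theoremc}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\bfw=(k,l)$, where $k,l$ are odd and coprime.
Complete $\bfw$ to a basis $\bfu,\bfw$ of~$\Lambda$.
Replacing $\bfu$ by $\bfu+\bfw$ if necessary, we get an odd basis.
Almost surely the conclusions of Lemma~\ref{lem-tame} and Theorem~\ref{thm-explicit} hold for all of the countably many choices of $\bfu,\bfw$ and~$N$.
Part~(i) follows, since all streets in the direction $\bfw$ are finite.

Next we show that the $N$-admissible numbers have Hausdorff dimension at least~$1/2$.
Put $g_n=((n+N)^9)!$, fix an integer $d\ge1$, and take $a_0=g_0$ and $a_n=b_ng_n$ with integers $g_n^d\le b_n<2g_n^d$ for $n\ge1$.
The interval of numbers with given digits $a_0,\ldots,a_n$ has length comparable to $(a_1\cdots a_n)^{-2}$, and two permitted values of $a_n$ are never consecutive integers.
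So Theorem~C applies with
\begin{displaymath}
m_n=g_n^d
\quad\mbox{and}\quad
\delta_n=c\,4^{-n}(g_1\cdots g_n)^{-2d-2},
\end{displaymath}
where $c>0$ is a constant.
Since $n+\log g_n=o(\log(g_1\cdots g_n))$, the dimension is at least $d/(2d+2)$.
Now let $d\to\infty$.

The directions of the vectors $\bfw$ are dense in the circle.
As $N\to\infty$, the directions $\bfu+\alpha\bfw$ with $N$-admissible $\alpha$ converge uniformly to that of~$\bfw$.
The map from $\alpha$ to the direction is locally bi-Lipschitz.
Hence every arc contains a set of ergodic directions of dimension at least~$1/2$.

It remains to see that ergodicity is a $G_\delta$ condition.
Let $\phi_t^\theta$ be the flow in direction $\theta$ on a component of~$\SSS$, and let $L_0^1$ be the space of integrable functions on this component with integral~$0$.
The flow is ergodic if and only if
\begin{equation}\label{eq-criterion}
\inf_{T>0}\left\Vert\frac{1}{T}\int_0^Tg\circ\phi_t^\theta\,\mathrm{d}t\right\Vert_1=0
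\quad\mbox{for every }g\in L_0^1.
\end{equation}
Indeed, \eqref{eq-criterion} makes every bounded invariant function orthogonal to~$L_0^1$, and so constant.
Conversely, if the flow is ergodic, then by the Hahn--Banach theorem the functions $f-f\circ\phi_t^\theta$, with $f$ integrable, span a dense subspace of~$L_0^1$, and on this subspace the averages tend to~$0$.
It suffices to check \eqref{eq-criterion} for a countable dense set of continuous functions with compact support away from the vertices.
For such $g$ and fixed~$T$, the norm is continuous in $\theta$ by dominated convergence.
So \eqref{eq-criterion} defines a $G_\delta$ set of directions.
There are only countably many components, and part~(ii) follows.
\end{proof}

We used the overlapping of trees only to close the streets in a \textit{dense} set of directions.
To get explicit ergodic directions, one pair of street directions is enough.
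Consider the following models.

(A) Each unit cell of the grid $\Zz^2$ is marked independently with probability $0<p<1$, and the trees are the marked cells.

(B) With the same marking, the trees are the marked cells that touch no other marked cell.

(C) In the periodic table with trees $\lambda+[0,2]^2$, $\lambda\in4\Zz^2$, each tree is removed independently with probability $p<1/8$.

(D) In the same periodic table, an arbitrary set of trees with $\lambda\in12\Zz^2$ is removed.
Up to scale, these are the $f$-configurations of~\cite{BCY}.

In (B), (C) and (D) the trees are disjoint and the table is connected.

\begin{thm}\label{thm-other}
Let $\bfu=(1,0)$ and $\bfw=(0,1)$ in models \emph{(A)} and \emph{(B)}, and let $\bfu=(1,1)$ and $\bfw=(-1,1)$ in models \emph{(C)} and \emph{(D)}.
Then for every sufficiently large~$N$, the conclusions of Theorem~\ref{thm-explicit} hold almost surely in \emph{(A)}, \emph{(B)} and \emph{(C)}, and for every configuration in \emph{(D)}.
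In \emph{(A)}, we may take $N=25$ whenever $p\ge1/625$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm-general}, we need only check \eqref{eq-tame}.

In (A) and (B) the unfolded surface has four squares over each free cell, so it is $4$-planar.
Its streets lie over the maximal runs of free cells in the rows and columns.
In (A), this gives $\Pp(E_z)\le4(1-p)^{D/2}$.
For $N=25$ and $p\ge1/625$, this is at most $4e^{-312}<D^{-14}$.
In (B), a cell is a tree with probability $p(1-p)^8$, independently for every third cell of a row or column.
So in both models $\Pp(E_z)$ decays exponentially in~$D$.

In (C) and (D) all vertices of trees lie in~$\Lambda$, and we form $\SSS(\bfu,\bfw)$ and its sites as in Section~\ref{sec2}.
In the periodic table, the center line of any street is a closed loop around one tree.
It joins the midpoints of the facing sides of the four neighboring trees.
Each tree touches four loops, and shares a loop with eight other trees.
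When trees are removed, a center line follows one of these loops until it reaches a removed tree, crosses the empty square, and continues on a loop that touches this square.
The removed trees that it visits thus form a connected set in a graph of degree~$8$.

In (C), the probability of a self-avoiding path of $n$ removed trees from a given tree is at most $(8p)^n$, so $\Pp(E_z)$ again decays exponentially in~$D$.
In (D), no two removed trees share a loop.
The streets are then uniformly bounded, and for large $N$ each configuration is $N$-tame as a constant random surface.
\end{proof}

Model (D) has bounded streets, and is close to the setting of~\cite{Ho}.
For it, Theorem~\ref{thm-other} complements the dense orbits of \cite[Theorem~6.9.1]{BCY}, which have different slopes, by ergodicity and uniform distribution.
We end with the two questions that our method leaves open.

\begin{opone}
In the model of Theorem~\ref{thm-main}, is almost every direction ergodic, in contrast to the periodic case?
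\end{opone}

\begin{optwo}
Suppose that the trees are centered at the points of a Poisson process in the plane.
Does an unbounded component of the table almost surely have an ergodic direction, or at least a dense orbit?
\end{optwo}

\end{document}
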